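\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title[Recurrence and transience on time-dependent domains]{Recurrence and transience of reflected Brownian motion and random walks on non-smooth time-dependent domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct normally reflected Brownian motion in an arbitrary increasing family of connected open sets $\Omega_t\subset\R^n$, with no regularity in space or time. We prove that it is recurrent if the union of the sets is recurrent, and transient if one of the sets is transient. In particular, it is always recurrent in the plane. It is also recurrent whenever $\int^\infty dt/|\Omega_t|=\infty$, and this criterion is sharp if $n\geq3$ and the sets contain concentric balls of comparable volume. The analogous theorem for random walks among increasing conductances proves conjectures of Dembo, Huang and Sidoravicius and of Amir, Benjamini, Gurel-Gurevich and Kozma. For decreasing conductances we show that both recurrence and transience can be destroyed, even if no conductance changes by more than a factor $1+\varepsilon$.

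\vspace{0.2cm}
\noindent 2020 \textit{Mathematics Subject Classification.} 60J60, 60J10, 35K20, 31C25.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In this article we relate the long-time behaviour of reflected Brownian motion in a growing domain to that of the same process in the frozen domains. For fixed domains, Rayleigh's monotonicity principle says that a subdomain of a recurrent domain is recurrent. We prove that this remains true when the subdomain grows in time in an arbitrary way, and we prove the corresponding statement for transience. We obtain the same results for random walks among increasing conductances, and we show that they fail for decreasing conductances.

Reflected diffusions in time-dependent domains have mostly been constructed through the Skorohod problem. Burdzy, Chen and Sylvester \cite{BCS} and Costantini, Gobet and El Karoui \cite{CGK} treated normal reflection in smooth domains. Nystr\"om and \"Onskog \cite{NO} obtained weak solutions with oblique reflection under an exterior sphere condition. Lundstr\"om and \"Onskog \cite{LO}, building on Dupuis and Ishii \cite{DI}, obtained strong solutions in domains that are Lipschitz in space and $\mathcal W^{1,p}$ in time. Their direction of reflection is smooth, which rules out the normal direction at a non-smooth boundary. A construction by time-dependent Dirichlet forms is due to Oshima \cite{Os}. Here we keep the normal direction and replace all regularity assumptions by monotonicity in time.

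Turning to long-time behaviour, Dembo, Huang and Sidoravicius \cite{DHS} studied reflected Brownian motion and simple random walk in domains of dimension $n\geq 3$ that grow like a ball of radius $\rho(t)$. They identified $\int^\infty\rho(t)^{-n}dt$ as the quantity that decides the type. They proved transience when it is finite, and recurrence when it is infinite under additional hypotheses on the shape and on $\rho$. They conjectured that these hypotheses are unnecessary. They also conjectured that simple random walk on growing subgraphs of a recurrent graph of bounded degree, such as $\Z^2$, is recurrent.

Amir, Benjamini, Gurel-Gurevich and Kozma \cite{ABGK} considered conductances that are monotone in time and lie between two comparable networks. They proved that on trees the walk has the type of these networks, whether the conductances increase or decrease. They showed that this can fail on $\Z^2$ if the conductances may depend on the past of the walk, and conjectured that it cannot fail when they are chosen in advance. For increasing conductances, transience was proved under isoperimetric hypotheses by Dembo, Huang, Morris and Peres \cite{DHMP}. Heat kernel estimates under volume doubling and Poincar\'e inequalities were obtained by Dembo, Huang and Zheng \cite{DHZ}. To our knowledge, the conjectures above have remained open, even for growing subgraphs of $\Z^2$.

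Our positive results use no heat kernel estimates. They come from testing the forward equation against the integral of its own solution over future times. This test function is classical in uniqueness proofs, see Ladyzhenskaya \cite{La}. The observation here is that, in a growing domain, it yields the $L^2$ norm of the total probability flux. That flux can then play the part of the finite-energy flow in the criterion of Lyons \cite{Ly}. For decreasing conductances we use a different idea. We build a circuit that amplifies any discrepancy between the occupation time of the walk and the effective resistance, and we substitute this circuit into itself.

We do not settle the more general conjecture in \cite{DHS} that compares two different growing families. We prove it when one of the families is constant in time. Our counterexamples are weighted graphs with unbounded weights, and we make no claim about shrinking Euclidean domains.

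The article has the following structure. Section \ref{DNA} contains the assumptions and the main results. Section \ref{test} introduces the test function, in continuous and in discrete form. We construct the reflected process in Section \ref{constr} and determine its type in Section \ref{type}. Increasing and decreasing conductances are treated in Sections \ref{incr} and \ref{decr}, respectively.

\section{Preliminaries and statement of main results}\label{DNA}

We write $D$ for the spatial gradient, $\|\cdot\|$ for the norm of $L^2(\R^n)$, $|E|$ for Lebesgue measure and $B(a,r)$ for an open ball. A function defined on an open set is extended by zero. Its gradient is computed inside that set and is then also extended by zero.

\subsection{Assumptions on the domain}

A \emph{growing domain} is a family $(\Omega_t)_{t\geq0}$ of nonempty connected open subsets of $\R^n$ such that
\begin{equation}\label{grow}
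\Omega_t=\bigcup_{0\le s<t}\Omega_s\qquad\text{for all }t>0 .
\end{equation}
We put $\Omega_\infty=\bigcup_t\Omega_t$. Condition \eqref{grow} says that the family is increasing, with the convention that it is left-continuous. The sets may be unbounded, may have cusps, slits or fractal boundaries, and may jump.

A fixed connected open set $O$ is \emph{recurrent} if there are $\chi_k\in H^1(O)$ with
\begin{equation}\label{rec}
0\le\chi_k\le1,\qquad \chi_k\to1\ \text{a.e. in }O,\qquad \|D\chi_k\|\to0 .
\end{equation}
It is \emph{transient} if, for some ball $B\Subset O$ and some constant $C$,
\begin{equation}\label{tra}
\Big|\int_Bh\,dx\Big|\le C\|Dh\|\qquad\text{for all }h\in H^1(O).
\end{equation}
These are the usual criteria for recurrence and transience of reflected Brownian motion in $O$, see \cite[Chapter 1]{FOT}. By restriction of functions, \eqref{rec} passes to smaller sets and \eqref{tra} passes to larger sets. In particular, $O$ is always recurrent if $n\le2$.

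\subsection{Statement of main results for reflected Brownian motion}

For $0\le s<T$, let $Q_{s,T}=\{(t,x):s<t<T,\ x\in\Omega_t\}$. This set is open by \eqref{grow}. Let $\cH_{s,T}$ be the space of $\psi\in L^2(Q_{s,T})$ with $D\psi\in L^2(Q_{s,T})$. For such $\psi$, put
\[
I\psi(t,x)=\int_t^T\psi(r,x)\,dr,\qquad s\le t\le T,\quad x\in\Omega_t .
\]
Since $(t,T)\times\Omega_t\subset Q_{s,T}$, we have $I\psi(t,\cdot)\in H^1(\Omega_t)$, with gradient $\int_t^TD\psi\,dr$. Throughout, $V$ denotes a nonnegative continuous function on $\R^n$ with compact support, possibly zero.

\begin{definition}
A function $f\in\cH_{s,T}$ is a weak solution of the forward problem with potential $V$ and data $h\in L^2(\Omega_s)$ if, for all $\psi\in\cH_{s,T}$,
\begin{equation}\label{weak}
\int_{Q_{s,T}}\Big(f\psi+\tfrac12\langle Df,DI\psi\rangle+Vf\,I\psi\Big)\,dx\,dt=\int_{\Omega_s}h\,I\psi(s,\cdot)\,dx .
\end{equation}
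\end{definition}

\begin{remark}
Suppose that the domain is smooth, with outer normal $\nu$ and outward boundary velocity $v$. An integration by parts shows that \eqref{weak} is the weak form of
\[
\partial_tf=\tfrac12\Delta f-Vf\ \text{ in }\Omega_t,\qquad \tfrac12\partial_\nu f+vf=0\ \text{ on }\partial\Omega_t .
\]
For $V=0$ this is the forward equation of the reflected Brownian motion of \cite{BCS}.
\end{remark}

For an open set $O$, let $P^O_t$ be the Neumann semigroup, that is, the semigroup of the form $\frac12\int_O|Dh|^2$ with domain $H^1(O)$. Given a partition $\cP=\{0=t_0<t_1<\dots\}$ of $[0,\infty)$, put $\Omega^\cP_t=\Omega_{t_k}$ for $t_k\le t<t_{k+1}$. Fix a probability density $f_0\in L^2$ with compact support in $\Omega_0$. Let $X^\cP$ be the Markov process with initial density $f_0$ that evolves by the Neumann semigroup of $\Omega_{t_k}$ during $[t_k,t_{k+1}]$.

\begin{theorem}\label{exist}
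Let $(\Omega_t)$ be a growing domain. The forward problem has a unique weak solution for all $s,T,V$ and $h$. The processes $X^\cP$ have continuous versions. As the mesh of $\cP$ tends to zero, they converge in law in $\mathcal C([0,\infty),\R^n)$ to a Markov process $X$ with $X(t)\in\overline{\Omega}_t$ for all $t$. If $f$ is the solution with potential $V$ and data $f_0$ at time $0$, then, for bounded continuous $\varphi$,
\begin{equation}\label{FK}
\EE\Big[\varphi(X(t))\,e^{-\int_0^tV(X(r))dr}\Big]=\int\varphi(x)f(t,x)\,dx .
\end{equation}
\end{theorem}

We call $X$ reflected Brownian motion in $(\Omega_t)$. It is \emph{recurrent} if, almost surely, it spends infinite time in every ball contained in $\Omega_\infty$. It is \emph{transient} if, almost surely, it eventually leaves every compact subset of $\Omega_\infty$ and does not return. Our main results for $X$ are the next two theorems.

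\begin{theorem}\label{rayleigh}
Let $(\Omega_t)$ be a growing domain.
\begin{enumerate}
\item[(i)] If $\Omega_\infty$ is recurrent, then $X$ is recurrent. In particular, $X$ is recurrent whenever $n\le2$.
\item[(ii)] If $\Omega_t$ is transient for some $t<\infty$, then $X$ is transient.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{volume}
Let $(\Omega_t)$ be a growing domain.
\begin{enumerate}
\item[(i)] If $\int_0^\infty dt/|\Omega_t|=\infty$, then $X$ is recurrent.
\item[(ii)] If $n\geq3$, $B(0,\rho(t))\subset\Omega_t$ for a positive nondecreasing function $\rho$, and $\int_0^\infty\rho(t)^{-n}dt<\infty$, then $X$ is transient.
\end{enumerate}
Consequently, if $n\geq3$, $B(0,\rho(t))\subset\Omega_t$ and $|\Omega_t|\le C\rho(t)^n$, then $X$ is recurrent or transient according as $\int_0^\infty\rho(t)^{-n}dt$ diverges or converges.
\end{theorem}

Theorem \ref{exist} is proved in Section \ref{constr}, and Theorems \ref{rayleigh} and \ref{volume} in Section \ref{type}. All three rest on the identity in Lemma \ref{key}.

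\subsection{Statement of main results for random walks}

Let $\cV$ be the vertex set of a countable, locally finite graph, in which loops are allowed. For $t=0,1,2,\dots$, let $c_t(x,y)=c_t(y,x)\geq0$ be deterministic conductances on its edges, and put $\pi_t(x)=\sum_yc_t(x,y)$. The walk starts at a vertex $o$ with $\pi_0(o)>0$, and
\[
\PP(X_{t+1}=y\mid X_0,\dots,X_t)=c_t(X_t,y)/\pi_t(X_t).
\]
We assume that $c_t$ is monotone in $t$ with a finite limit $c_\infty$, and that the edges with $c_\infty>0$ connect $\cV$. We write $R_t$ for effective resistance with respect to $c_t$. For the standard facts on networks that we use, see \cite[Chapter 2]{LP}.

\begin{theorem}\label{walk}
Suppose that $c_t$ is nondecreasing in $t$.
\begin{enumerate}
\item[(i)] If the network $c_\infty$ is recurrent, or if $\sum_t\big(\sum_x\pi_t(x)\big)^{-1}=\infty$, then the walk almost surely visits every vertex infinitely often.
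\item[(ii)] We have
\begin{equation}\label{green}
\sum_{t\geq0}\frac{\PP(X_t=o)}{\pi_t(o)}\le2R_0(o,\infty).
\end{equation}
If $R_0(o,\infty)<\infty$, then the walk almost surely visits every vertex finitely often.
\end{enumerate}
\end{theorem}

Conductances with values in $\{0,1\}$ give the two recurrence statements conjectured in \cite{DHS}.

\begin{corollary}
Simple random walk on a deterministic increasing sequence of connected subgraphs $\mathbb D_t$ of a graph $\mathbb G$ of bounded degree is recurrent if $\mathbb G$ is recurrent, for instance if $\mathbb G=\Z^2$. It is also recurrent if $\sum_t1/|\mathbb D_t|=\infty$, where $|\mathbb D_t|$ is the number of vertices.
\end{corollary}

Theorem \ref{walk} proves the conjecture of \cite{ABGK} for increasing conductances. The following theorem shows that the statement for decreasing conductances is false in both directions.

\begin{theorem}\label{counter}
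Let $K>1$. Each of the following occurs for some graph with deterministic conductances $c_0\geq c_1\geq\dots\geq c_\infty\geq c_0/K$.
\begin{enumerate}
\item[(i)] All the networks $c_t$, $0\le t\le\infty$, are recurrent, but the walk almost surely visits $o$ finitely often.
\item[(ii)] All the networks $c_t$, $0\le t\le\infty$, are transient, but the walk almost surely visits $o$ infinitely often.
\end{enumerate}
\end{theorem}

\section{The test function}\label{test}

In this section we derive the two relations behind our positive results. We begin with the continuous one.

\begin{lemma}\label{key}
Let $f$ be a weak solution with potential $V$ and data $h$ at time $s$, and put
\[
G(x)=\int_s^Tf(t,x)\,dt,\qquad J(x)=\int_s^TDf(t,x)\,dt .
\]
Then $G|_{\Omega_s}\in H^1(\Omega_s)$, its gradient is $J|_{\Omega_s}$, and
\begin{equation}\label{identity}
\int_s^T\|f(t)\|^2dt+\frac14\|J\|^2+\frac12\int VG^2dx=\int hG\,dx .
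\end{equation}
In particular, weak solutions are unique.
\end{lemma}

\noindent\textbf{Proof.} The first assertion holds since $G=If(s,\cdot)$ on $\Omega_s$. Take $\psi=f$ in \eqref{weak}. For almost every $x$, the function $j(t)=\int_t^TDf(r,x)\,dr$ is absolutely continuous on $[s,T]$, with $j(s)=J(x)$ and $j(T)=0$. It equals $DIf(t,x)$ when $(t,x)\in Q_{s,T}$, and $Df(t,x)=0$ otherwise. Hence
\[
\int_s^T\langle Df,DIf\rangle\,dt=-\int_s^T\langle j',j\rangle\,dt=\tfrac12|J(x)|^2 .
\]
In the same way, $\int_s^Tf\,If\,dt=\frac12G(x)^2$. Integration in $x$ gives \eqref{identity}. If $h=0$, then \eqref{identity} forces $f=0$. \hfill$\Box$

\vspace{0.2cm}

Note that $-J/2$ is the total flux of probability. It is not a gradient on $\Omega_\infty$, since different points join the domain at different times.

We next consider nondecreasing conductances. Orient each edge $e$, let $\nabla\varphi(e)$ be the increment of $\varphi$ along $e$, and put
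\[
\cE_t(\varphi,\psi)=\sum_ec_t(e)\nabla\varphi(e)\nabla\psi(e),\qquad \cE_t(\varphi)=\cE_t(\varphi,\varphi),\qquad(\varphi,\psi)=\sum_y\varphi(y)\psi(y).
\]
Start the walk at a vertex $x$ with $\pi_0(x)>0$, and kill it on a set $Z\not\ni x$, which may be empty. Let $p_t(y)$ be the probability that it is alive and at $y$ at time $t$. Put $f_t=p_t/\pi_t$, with $f_t(y)=0$ if $\pi_t(y)=0$. These functions have finite support and vanish on $Z$. By the definition of the walk,
\begin{equation}\label{dweak}
(p_t-p_{t+1},\varphi)=\cE_t(f_t,\varphi)\qquad\text{whenever }\varphi=0\text{ on }Z .
\end{equation}

\begin{lemma}\label{dkey}
Fix $T$, and put $G=\sum_{t=0}^Tf_t$ and $J=\sum_{t=0}^Tc_t\nabla f_t$. Then each of the quantities
\[
\sum_{t=0}^T(p_t,f_t),\qquad \cE_0(G),\qquad\sum_{e:\,c_\infty(e)>0}\frac{J(e)^2}{c_\infty(e)}
\]
is at most $2G(x)$.
\end{lemma}

\noindent\textbf{Proof.} Let $G_s=\sum_{t=s}^Tf_t$, so that $G_0=G$ and $G_{T+1}=0$. In \eqref{dweak} at time $s$, take
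\[
\varphi=G_s+G_{s+1}=2G_s-f_s=2G_{s+1}+f_s .
\]
Since $f_s=G_s-G_{s+1}$, this gives
\[
\cE_s(G_s)-\cE_s(G_{s+1})=2(p_s,G_s)-2(p_{s+1},G_{s+1})-(p_s+p_{s+1},f_s).
\]
We sum over $0\le s\le T$ and obtain, with $c_{-1}=0$,
\begin{equation}\label{didentity}
\sum_{s=0}^T\sum_e(c_s-c_{s-1})(e)\,|\nabla G_s(e)|^2+\sum_{s=0}^T(p_s+p_{s+1},f_s)=2G(x).
\end{equation}
All terms are nonnegative, so the first two bounds follow. Summation by parts gives $J=\sum_{s=0}^T(c_s-c_{s-1})\nabla G_s$. By the Cauchy--Schwarz inequality,
\[
J^2\le c_T\sum_{s=0}^T(c_s-c_{s-1})|\nabla G_s|^2
\]
on every edge. Together with \eqref{didentity}, this proves the third bound. \hfill$\Box$

\section{Construction of the reflected process}\label{constr}

We use the following standard properties of the Neumann semigroup of an arbitrary open set $O$, see \cite{Da,St}. It preserves positivity and the integral of nonnegative functions. Moreover, if $\phi\geq0$ is Lipschitz with constant $L$, then
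\begin{equation}\label{davies}
\|e^\phi P^O_th\|\le e^{L^2t/2}\|e^\phi h\| .
\end{equation}
These properties are inherited by the evolution in $(\Omega^\cP_t)$, because nothing happens at a partition point except extension by zero.

\begin{lemma}\label{conv}
Let $\cP_j$ be partitions with mesh tending to zero, and let $h_j\in L^2(\Omega_s^{\cP_j})$ converge weakly in $L^2(\R^n)$ to $h$. Let $f_j(t)$ be obtained by evolving $h_j$ from time $s$ in $(\Omega_t^{\cP_j})$, with the potential $V$ added to the Neumann forms. Then $f_j(t)$ converges weakly for every $t\in[s,T]$, and the limit $f$ is the weak solution with data $h$. For $t\in[s,T]$ and $\chi\in H^1(\Omega_\infty)$,
\begin{gather}
\int f(t)\chi\,dx=\int h\chi\,dx-\int_s^t\!\int\Big(\tfrac12\langle Df,D\chi\rangle+Vf\chi\Big)dx\,dr,\label{flux}\\
\int_t^T\|Df(r)\|^2dr\le\|f(t)\|^2 .\label{energy}
\end{gather}
\end{lemma}

\noindent\textbf{Proof.} The energy inequality on each interval of the partition gives
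\begin{equation}\label{energyj}
\|f_j(t)\|^2+\int_s^t\|Df_j(r)\|^2dr\le\|h_j\|^2 .
\end{equation}
Let $\psi\in\cH_{s,T}$. On each of the cylinders that make up the $j$th domain, $I\psi$ is an admissible test function. The boundary terms at the partition points cancel, since $f_j$ is extended by zero. Hence $f_j$ and $h_j$ satisfy \eqref{weak}. For the same reason they satisfy \eqref{flux}.

By \eqref{energyj}, along a subsequence, $f_j$ and $Df_j$ converge weakly in $L^2(Q_{s,T})$. Every compact subset of $Q_{s,T}$ lies in the interior of the $j$th space-time domain for large $j$, by \eqref{grow}. So the limit of $Df_j$ is the gradient of the limit $f$ of $f_j$, and $f$ is a weak solution. By Lemma \ref{key}, the whole sequence converges. The right-hand side of \eqref{flux} for $f_j$ now converges for every $t$. Since $H^1(\Omega_\infty)$ is dense in $L^2(\Omega_\infty)$, it follows that $f_j(t)$ converges weakly for every $t$. The limit is a version of $f$ that satisfies \eqref{flux}.

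Apply what we have proved from time $t$, with data $f_j(t)$. This shows that $f$, restricted to $[t,T]$, is the weak solution with data $f(t)$. That solution can also be approximated using the fixed data $f(t)$ and partitions that contain $t$. Then \eqref{energyj} and weak lower semicontinuity give \eqref{energy}. \hfill$\Box$

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{exist}.} Existence and uniqueness of weak solutions follow from Lemmas \ref{conv} and \ref{key}.

To prove tightness, let $f^\cP(s)$ be the density of $X^\cP(s)$, and let $s<t\le T$ with $\delta=\sqrt{t-s}\le1$. Tile $\R^n$ by cubes $C_i$ of side $\delta$. By \eqref{davies} with $\phi=\operatorname{dist}(\cdot,C_i)/\delta$,
\[
\PP\big(X^\cP(s)\in C_i,\ X^\cP(t)\in C_k\big)\le C\delta^{n/2}\|1_{C_i}f^\cP(s)\|\,e^{-\operatorname{dist}(C_i,C_k)/\delta}.
\]
We sum over $k$, apply the Cauchy--Schwarz inequality in $i$, and use \eqref{davies} with $\phi=|x|$. This yields
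\[
\EE|X^\cP(t)-X^\cP(s)|^4\le C\delta^4\sum_i\delta^{n/2}\|1_{C_i}f^\cP(s)\|\le C\delta^4\|e^{|x|}f^\cP(s)\|\le C_T(t-s)^2 ,
\]
uniformly in $\cP$. By Kolmogorov's criterion, the processes have continuous versions and their laws are tight.

Let $U_{s,t}h$ denote the value at time $t$ of the solution with $V=0$ and data $h$ at time $s$. Let $s_1<\dots<s_k$, and let $\varphi_1,\dots,\varphi_k$ be continuous with compact support. By repeated use of Lemma \ref{conv}, every limit point $X$ satisfies
\begin{equation}\label{fdd}
\EE\prod_{i=1}^k\varphi_i(X(s_i))=\int\varphi_k\,U_{s_{k-1},s_k}\big(\varphi_{k-1}\cdots U_{s_1,s_2}(\varphi_1U_{0,s_1}f_0)\big)\,dx .
\end{equation}
This determines the law of $X$ and shows that it is Markov. For each $t$ we have $X(t)\in\Omega_t$ almost surely. Applying this at rational times and using continuity, we get $X(t)\in\overline\Omega_t$ for all $t$. Finally, \eqref{FK} holds for $X^\cP$ by Trotter's product formula. It passes to the limit for compactly supported $\varphi$, since the functional on the left is bounded and continuous on path space. This implies the general case. \hfill$\Box$

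\begin{remark}\label{shift}
We record two consequences of \eqref{fdd}. First, conditionally on $X(s)\in E$, where $E\subset\Omega_s$ is compact, $X(s+\cdot)$ is reflected Brownian motion in $(\Omega_{s+t})_{t\geq0}$. Such events exhaust the probability space. So, when proving recurrence or transience, we may move the origin of time to any $s$.

Second, let $\chi\in\mathcal C_c^\infty(\Omega_0)$. By \eqref{flux} and the Markov property,
\[
\chi(X(t))-\frac12\int_0^t\Delta\chi(X(r))\,dr
\]
is a martingale. Applying this also to $\chi^2$ shows that its quadratic variation is $\int_0^t|D\chi|^2(X(r))\,dr$.
\end{remark}

\section{Recurrence and transience in growing domains}\label{type}

In this section $f\geq0$ is the solution with data $f_0$ at time $0$, and $G$ and $J$ are as in Lemma \ref{key}. We write
\[
A=\int f_0G\,dx .
\]
The quantities $G$, $J$ and $A$ depend on $T$, but the constants $C$ do not. Let $E\subset\Omega_0$ be compact, and let $w\in L^2$ be nonnegative and nonzero, with compact support in $\Omega_0$. Since $\Omega_0$ is connected, $E$ and the support of $w$ lie in a smooth connected set $O\Subset\Omega_0$. Poincar\'e's inequality in $O$ and \eqref{identity} give
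\begin{equation}\label{poincare}
\|1_EG\|\le C\Big(\|J\|+\int wG\,dx\Big)\le C\Big(\sqrt A+\int wG\,dx\Big).
\end{equation}
With $E$ the support of $f_0$, we obtain in particular
\begin{equation}\label{Abound}
A\le C\Big(\sqrt A+\int wG\,dx\Big).
\end{equation}

\noindent\textbf{Proof of Theorems \ref{rayleigh}(i) and \ref{volume}(i).} Let $V$ be nonzero, with compact support in $\Omega_\infty$. It suffices to prove that $\int_0^\infty V(X(t))\,dt=\infty$ almost surely. By Remark \ref{shift}, we may assume that $V$ is supported in $\Omega_0$. Let $f$ be the solution with potential $V$. By \eqref{FK},
\[
m(t):=\int f(t)\,dx=\EE\,e^{-\int_0^tV(X(r))dr},\qquad\int VG\,dx=1-m(T).
\]
The function $m(t)$ decreases to a limit $m$, and we must show that $m=0$. By \eqref{Abound} with $w=V$, we have $A\le C$. Hence \eqref{identity} gives
\begin{equation}\label{bounds}
\int_0^\infty\|f(t)\|^2dt<\infty,\qquad\sup_T\|J\|\le C .
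\end{equation}

By the Cauchy--Schwarz inequality, $\|f(t)\|^2\geq m^2/|\Omega_t|$. So $m=0$ if $\int_0^\infty dt/|\Omega_t|=\infty$. This proves Theorem \ref{volume}(i).

Suppose instead that $\Omega_\infty$ is recurrent, and take $\chi_k$ as in \eqref{rec}. By \eqref{flux} and \eqref{bounds},
\[
1-m\geq\int VG\chi_k\,dx\geq\int f_0\chi_k\,dx-C\|D\chi_k\|-\|f(T)\|\,\|\chi_k\| .
\]
By \eqref{bounds}, $\|f(T)\|\to0$ along some sequence $T\to\infty$. We take this limit and then let $k\to\infty$. The result is $1-m\geq1$, which proves Theorem \ref{rayleigh}(i). \hfill$\Box$

\vspace{0.2cm}

For the rest of this section, $V=0$.

\begin{lemma}\label{leave}
If $\sup_TA<\infty$, then almost surely $X$ eventually leaves every compact subset of $\Omega_0$ and does not return.
\end{lemma}

\noindent\textbf{Proof.} By \eqref{poincare} with $w=f_0$, the expected total time spent in any compact subset of $\Omega_0$ is finite. Given such a set, choose $\chi\in\mathcal C_c^\infty(\Omega_0)$ with $\chi\geq0$ and $\chi=1$ on it. The martingale in Remark \ref{shift} is then bounded in $L^2$, and $\int_0^\infty|\Delta\chi(X(t))|\,dt<\infty$ almost surely. So $\chi(X(t))$ converges almost surely. The limit is zero, because $\int_0^\infty\chi(X(t))\,dt<\infty$. \hfill$\Box$

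\vspace{0.2cm}

The hypotheses of Theorems \ref{rayleigh}(ii) and \ref{volume}(ii) are preserved when the origin of time is moved, and every compact subset of $\Omega_\infty$ lies in some $\Omega_s$. By Remark \ref{shift} and Lemma \ref{leave}, it therefore suffices to bound $A$.

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{rayleigh}(ii).} We may assume that $\Omega_0$ is transient. By \eqref{tra} and Lemma \ref{key}, $\int_BG\,dx\le C\|J\|\le C\sqrt A$. Now \eqref{Abound} with $w=1_B$ gives $A\le C$. \hfill$\Box$

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{volume}(ii).} For $k\geq0$, put
\[
r_k=2^k\rho(0),\qquad B_k=B(0,r_k),\qquad s_k=k+\inf\{t:\rho(t)\geq r_k\}.
\]
Then $s_0=0$ and $B_k\subset\Omega_{s_k}$. Since $\sum_kr_k^{-n}1_{\{\rho(t)<r_k\}}\le C\rho(t)^{-n}$, the hypothesis implies
\begin{equation}\label{sk}
\sum_k\frac{s_{k+1}}{|B_k|}<\infty,\qquad\text{and hence}\qquad\log(1+s_k)\le C(k+1).
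\end{equation}
By \eqref{energy} and \eqref{identity},
\[
\int_0^T(1+t)\|Df(t)\|^2dt\le\|f_0\|^2+\int_0^T\|f(t)\|^2dt\le C(1+A).
\]
Let $G^k=\int_{s_k\wedge T}^Tf\,dt$. On $B_k$, the gradient of $G^k$ is $J-\int_0^{s_k\wedge T}Df\,dt$. Therefore, by the Cauchy--Schwarz inequality,
\begin{equation}\label{DGk}
\|DG^k\|_{L^2(B_k)}\le2\sqrt A+C\sqrt{(1+A)\log(1+s_k)}\le C\sqrt{(k+1)(1+A)} .
\end{equation}

Let $a_k$ be the average of $G^k$ over $B_k$, so that $a_k=0$ for large $k$. We compare both $a_k$ and $a_{k+1}$ with the average of $G^{k+1}$ over $B_k$. Using Poincar\'e's inequality in $B_{k+1}$ for the second comparison, we get
\[
a_k-a_{k+1}\le\Big(\frac{s_{k+1}}{|B_k|}\int_{s_k\wedge T}^{s_{k+1}\wedge T}\|f(t)\|^2dt\Big)^{1/2}+Cr_k^{1-n/2}\|DG^{k+1}\|_{L^2(B_{k+1})} .
\]
Sum over $k$. The first terms add up to at most $C\sqrt A$, by \eqref{sk} and \eqref{identity}. The second terms add up to at most $C\sqrt{1+A}$, by \eqref{DGk} and because $n\geq3$. Thus $a_0\le C\sqrt{1+A}$. Since $G^0=G\geq0$, inequality \eqref{Abound} with $w=1_{B(0,r_0/2)}$ gives $A\le C\sqrt{1+A}$. Hence $A\le C$. \hfill$\Box$

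\section{Random walks among increasing conductances}\label{incr}

We now repeat the argument of Section \ref{type}, with Lemma \ref{dkey} in place of Lemma \ref{key}.

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{walk}.} We start with (ii). Apply Lemma \ref{dkey} with $x=o$ and $Z=\emptyset$. Since $G$ has finite support, Dirichlet's principle gives
\[
G(o)^2\le R_0(o,\infty)\,\cE_0(G)\le2R_0(o,\infty)\,G(o).
\]
Letting $T\to\infty$, we obtain \eqref{green}. Suppose that $R_0(o,\infty)<\infty$ and that the walk is at $z$ at time $s$. Then $z$ is connected to $o$ in the network $c_s$, so $R_s(z,\infty)<\infty$. Restart the walk at that time. By \eqref{green}, the expected number of further visits to $z$ is at most $2\pi_\infty(z)R_s(z,\infty)<\infty$.

To prove (i), fix a vertex $z$. For large $s$, both $z$ and $X_s$ are connected to $o$ in the network $c_s$. After a shift of time, it suffices to show that the walk hits $z$ almost surely when started at a vertex $x\neq z$ with $R:=R_0(x,z)<\infty$. Let $m$ be the probability that it does not, and apply Lemma \ref{dkey} with $Z=\{z\}$. Since $G(z)=0$, we have $G(x)^2\le R\,\cE_0(G)\le2RG(x)$, that is, $G(x)\le2R$. Hence, for every $T$,
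\begin{equation}\label{dbounds}
\sum_{t=0}^\infty(p_t,f_t)\le4R,\qquad\sum_e\frac{J(e)^2}{c_\infty(e)}\le4R .
\end{equation}
By the Cauchy--Schwarz inequality, $(p_t,f_t)\geq m^2/\sum_y\pi_t(y)$. So $m=0$ under the second hypothesis in (i).

Suppose that $c_\infty$ is recurrent. Given $\varepsilon>0$, choose a finitely supported $\chi$ with $\chi(z)=1$ and $\cE_\infty(\chi)\le\varepsilon^2$. Then $|1-\chi(x)|\le\varepsilon\sqrt R$. Summing \eqref{dweak} over $0\le t\le T$ with $\varphi=1-\chi$, and using \eqref{dbounds}, we find
\[
(p_{T+1},1-\chi)=1-\chi(x)+\sum_eJ(e)\nabla\chi(e)\le3\varepsilon\sqrt R .
\]
For every $y$, we have $p_t(y)^2\le\pi_\infty(y)(p_t,f_t)\to0$. So the left-hand side tends to $m$ as $T\to\infty$. As $\varepsilon$ is arbitrary, $m=0$. \hfill$\Box$

\section{Random walks among decreasing conductances}\label{decr}

In this section we prove Theorem \ref{counter}. Fix $K>1$. We first work with an idealized walk, which is held at each vertex until that vertex is released. At the end we reproduce this behaviour with heavy loops.

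\begin{definition}\label{scheme}
A scheme $\cN$ consists of a finite connected graph, a partition of its vertices into classes $\cV_1,\dots,\cV_{m+1}$, and positive conductances
\[
\kappa_1\geq\kappa_2\geq\dots\geq\kappa_{m+1}\geq\kappa_1/K .
\]
The classes $\cV_1$ and $\cV_{m+1}$ are single vertices, called the entry and the exit. The walk of the scheme starts at the entry and runs through the phases $k=1,\dots,m$. In phase $k$, the vertices of $\cV_1\cup\dots\cup\cV_k$ are released and the others are frozen. The walker moves according to $\kappa_k$ until it is at a frozen vertex, and then waits for the next phase.
\end{definition}

After phase $m$ the walker is at the exit. Let $\mu_k$ be its law after phase $k$, with $\mu_0$ the point mass at the entry. Let $\phi_k(y)$ be the expected number of steps taken from $y$ in phase $k$, divided by $\sum_{y'}\kappa_k(y,y')$. Then $\phi_k$ vanishes at the frozen vertices. Counting arrivals and departures gives
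\begin{equation}\label{balance}
L_k\phi_k=\mu_{k-1}-\mu_k,\qquad\text{where }L_ku(y)=\sum_{y'}\kappa_k(y,y')(u(y)-u(y')).
\end{equation}
We attach two positive numbers to a scheme. Its \emph{resistance} $r$ is the effective resistance between entry and exit for $\kappa_{m+1}$. Its \emph{cost} is $g=\sum_k\phi_k(\text{entry})$.

The cost has the following meaning. Join the entry to an absorbing vertex by an edge of conductance $\eta$, and let $p(\eta)$ be the probability of absorption. Then $p(\eta)/\eta$ is the sum that defines $g$, computed for the modified walk. This sum depends smoothly on $\eta\geq0$, by \eqref{balance}, so
\begin{equation}\label{load}
p(\eta)=g\eta+O(\eta^2)\qquad\text{as }\eta\to0 .
\end{equation}
Dividing all conductances by $\lambda>0$ multiplies $r$ and $g$ by $\lambda$, and replaces $p(\eta)$ by $p(\lambda\eta)$. Let $\Gamma$ be the set of all ratios $g/r$ of schemes. We shall show that $\Gamma$ is neither bounded nor bounded away from zero.

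\begin{lemma}\label{seed}
The set $\Gamma$ contains a number smaller than $1$ and a number larger than $1$.
\end{lemma}

\noindent\textbf{Proof.} A single edge with $\kappa_1=K$ and $\kappa_2=1$ has $g=1/K$ and $r=1$.

Next take four vertices $s,x,y,z$, which form the classes in this order. The edges $sx$, $sy$ and $yz$ have conductance $1$, and $xz$ has conductance $2$. The edge $xy$ has conductance $K$ in phases $1$ and $2$, and conductance $1$ afterwards. Let $u$ be the voltage of the unit current from $s$ to $z$ in the final network, with $u(z)=0$ and $u(s)=r$. Harmonicity at $x$ and $y$ gives $5u(x)=4u(y)>0$. By \eqref{balance} and the symmetry of $L_k$,
\[
r=\sum_k(u,L_k\phi_k)=\sum_k(L_ku,\phi_k)=g+(K-1)(u(x)-u(y))\,\phi_2(x).
\]
The last term is negative, so $g>r$. \hfill$\Box$

\vspace{0.2cm}

The next lemma contains the amplifying circuit. Put $S_0=2/(1+2K)$ and $S_1=2/3$. For $\gamma,h>0$, define
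\[
a=\Big(\frac{S_0}{S_0+h}\Big)^\gamma,\qquad b=\Big(\frac{S_1+h}{S_1+2h}\Big)^\gamma
\]
and
\begin{equation}\label{Phi}
\Phi_h(\gamma)=\frac2{1+h}\Big[\frac\gamma2+\frac{S_0}4(1-a)+\Big(1-\frac a2\Big)(1-b)\Big(h+\frac{S_1}2\Big)\Big].
\end{equation}

\begin{lemma}\label{amplify}
If $\gamma\in\Gamma$ and $h>0$, then $\Phi_h(\gamma)$ belongs to the closure of $\Gamma$.
\end{lemma}

\noindent\textbf{Proof.} Let $\cN$ be a scheme with $r=1$ and $g=\gamma$, let $p$ be as in \eqref{load}, and let $N$ be a large integer. We build a new scheme with entry $s$, exit $z$ and two further distinguished vertices $x$ and $y$.

Join $s$ to $x$, and $s$ to $y$, by one copy of $\cN$ each, both with entry $s$. Join $x$ to $z$, and $y$ to $z$, by one chain each. A chain consists of $N$ copies of $\cN$ in series, directed towards $z$, each rescaled to have resistance $h/N$. Finally, join $x$ to $y$ by a single edge, the bridge.

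Each copy keeps its initial conductances until it is run, and its final conductances after it has been run. The phases are grouped in three stages.
\begin{enumerate}
\item[1.] The two copies at $s$ are run simultaneously, with corresponding classes merged.
\item[2.] The copies in the chain from $x$ to $z$ are run one after another.
\item[3.] The copies in the chain from $y$ to $z$ are run one after another.
\end{enumerate}
The bridge has conductance $K$ during stages 1 and 2, and conductance $1$ afterwards. This is a scheme in the sense of Definition \ref{scheme}. In its final network no current passes through the bridge, by symmetry, so its resistance is $(1+h)/2$. We compute its cost stage by stage.

\emph{Stage 1.} The vertices $x$ and $y$ are frozen, so the bridge is not used. Identifying the two copies turns the walk into the walk of $\cN$. Since the total conductance at $s$ is doubled, this stage contributes $\gamma/2$ to the cost. It leaves the walker at $x$ or at $y$, with probability $1/2$ each.

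\emph{Stage 2.} The vertex $y$ is still frozen. The two copies at $s$ and the bridge form a network of resistance $(1/2+K)^{-1}=S_0$ between $x$ and $y$. Consider the copy whose entry $w$ lies at resistance $\xi=jh/N$ from $x$, where $0\le j<N$. While this copy is run, the part of the graph behind $w$ has fixed conductances, and it connects $w$ to $y$ with resistance $S_0+\xi$. For the purpose of hitting probabilities, this part may be replaced by one edge. By \eqref{load}, a walker at $w$ is therefore diverted to $y$ with probability
\[
p\Big(\frac{h}{N(S_0+\xi)}\Big)=\frac{\gamma h}{N(S_0+\xi)}+O(N^{-2}).
\]
Otherwise it reaches the exit of the copy. As $N\to\infty$, the probability that a walker at $x$ passes the whole chain tends to
\[
\exp\Big(-\gamma\int_0^h\frac{d\xi}{S_0+\xi}\Big)=a .
\]

Let $q$ be the unconditional probability of diversion while this copy is run, and sum the functions $\phi_k$ over the corresponding phases. By \eqref{balance}, on the part behind $w$ this sum is the voltage of a current of strength $q$ from $w$ to $y$, and it vanishes at $y$. So it equals $qS_0$ at $x$ and $qS_0/2$ at $s$. The numbers $q$ for the $N$ copies add up to $(1-a)/2+o(1)$. Hence stage 2 contributes $S_0(1-a)/4+o(1)$ to the cost. It leaves the walker at $y$ with probability $1-a/2+o(1)$, and otherwise at $z$.

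\emph{Stage 3.} The network between $x$ and $y$ formed by the two copies at $s$ and the bridge now has resistance $S_1$. Consider the copy whose entry lies at resistance $\xi$ from $y$. The part of the graph behind it leads through $y$ and $x$ to the frozen vertex $z$, with resistance $\xi+S_1+h$. As before, the probability that a walker at $y$ passes the whole chain without being diverted tends to
\[
\exp\Big(-\gamma\int_0^h\frac{d\xi}{S_1+h+\xi}\Big)=b .
\]
A diverted current of strength $q$ gives the voltage $qh$ at $x$, the voltage $q(h+S_1)$ at $y$, and the voltage $q(h+S_1/2)$ at $s$. So stage 3 contributes $(1-a/2)(1-b)(h+S_1/2)+o(1)$.

Adding the three contributions and dividing by $(1+h)/2$, we see that the ratio of the new scheme tends to $\Phi_h(\gamma)$ as $N\to\infty$. \hfill$\Box$

\begin{lemma}\label{unbounded}
We have $\inf\Gamma=0$ and $\sup\Gamma=\infty$.
\end{lemma}

\noindent\textbf{Proof.} For fixed $\gamma>0$ and $h\to0$, Taylor's formula gives
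\begin{align*}
\frac{S_0}4(1-a)&=\frac{\gamma h}4-\frac{\gamma(\gamma+1)h^2}{8S_0}+O(h^3),\\
1-\frac a2&=\frac12\Big(1+\frac{\gamma h}{S_0}\Big)+O(h^2),\\
(1-b)\Big(h+\frac{S_1}2\Big)&=\frac{\gamma h}2\Big(1-\frac{(\gamma-1)h}{2S_1}\Big)+O(h^3).
\end{align*}
We insert these in \eqref{Phi} and use $1/S_0-1/S_1=K-1$. The result is
\begin{equation}\label{expansion}
\Phi_h(\gamma)=\gamma+\tfrac14(K-1)\gamma(\gamma-1)h^2+O(h^3).
\end{equation}
Since $\Phi_h$ is continuous, Lemma \ref{amplify} shows that $\Phi_h(\gamma)\in\overline\Gamma$ for every positive $\gamma\in\overline\Gamma$. Suppose that $\gamma=\sup\Gamma$ is finite. Then $\gamma>1$ by Lemma \ref{seed}, and \eqref{expansion} gives $\Phi_h(\gamma)>\gamma$ for small $h$, a contradiction. Similarly, if $\gamma=\inf\Gamma$ is positive, then $\gamma<1$ and $\Phi_h(\gamma)<\gamma$ for small $h$, which is again impossible. \hfill$\Box$

\vspace{0.2cm}

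\noindent\textbf{Proof of Theorem \ref{counter}.} We place schemes $\cN_1,\cN_2,\dots$ in series, join $o$ to the entry of $\cN_1$ by an edge of conductance $1$, and run the schemes one after another. The graph is locally finite. Let $r_i$ and $p_i$ belong to $\cN_i$, and put $\rho_i=1+r_1+\dots+r_{i-1}$.

Let $E_i$ be the event that the idealized walker visits $o$ while $\cN_i$ is run. Each run starts at the entry of its scheme, so these events are independent. The part of the graph behind that entry connects it to $o$ with resistance $\rho_i\geq1$. Hence $\PP(E_i)=p_i(1/\rho_i)$.

We choose the schemes in blocks. Block $j\geq1$ consists of $N_j$ copies of a scheme with ratio $\gamma_j$, each rescaled to have resistance $\ell_j/N_j$. By \eqref{load}, we can take $N_j$ so large that
\[
\frac{\gamma_j\ell_j}{2N_j\rho_i}\le\PP(E_i)\le\frac{2\gamma_j\ell_j}{N_j\rho_i}\qquad\text{for all $i$ in block }j .
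\]
Lemma \ref{unbounded} allows the following two choices.

For (i), take $\ell_j=1$ and $\gamma_j\le2^{-j}$. The final network has infinite resistance from $o$ to infinity, and $\sum_i\PP(E_i)<\infty$.

For (ii), take $\ell_j=2^{-j}$ and $\gamma_j\geq2^j$. The final network has resistance $2$ from $o$ to infinity, and $\sum_i\PP(E_i)=\infty$.

By the Borel--Cantelli lemmas, almost surely finitely many $E_i$ occur in case (i), and infinitely many in case (ii). In both cases the conductances in every phase lie between the final ones and $K$ times the final ones. So all these networks have the same type.

It remains to realize the idealized walk in deterministic time. Enumerate the classes of the infinite graph as $\cV_1=\{o\},\cV_2,\dots$, and let $\kappa_k$ be its conductances in phase $k$. At each vertex of $\cV_k$ we attach a loop of constant conductance $M_k$. Loops do not affect effective resistances. On the other edges we put $c_t=\kappa_k$ for $T_{k-1}\le t<T_k$, where $0=T_0<T_1<\dots$.

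The numbers $M_k$ and $T_k$ are chosen inductively. Given $T_{k-1}$, take $M_k$ so large that, with probability at least $1-2^{-k}$, the walk makes no step from $\cV_k$ before time $T_{k-1}$ other than along a loop. Then take $T_k$ so large that the walk with conductances $\kappa_k$ and these loops, started anywhere in the finite set $\cV_1\cup\dots\cup\cV_k$, leaves that set within $T_k-T_{k-1}$ steps with probability at least $1-2^{-k}$. By the Borel--Cantelli lemma, almost surely, both of the following hold for all large $k$.
\begin{enumerate}
\item[(a)] Every step from $\cV_k$ before time $T_{k-1}$ is along a loop.
\item[(b)] The walk is outside $\cV_1\cup\dots\cup\cV_k$ at some time in $[T_{k-1},T_k]$.
\end{enumerate}
Thus, for all large $k$, the walk reaches a later class during $[T_{k-1},T_k]$ and stays at that vertex until time $T_k$. With its loops erased, it therefore obeys the rule of phase $k$ during this interval.

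Suppose now that $i$ is large and that $\cV_k$ consists of the entry of $\cN_i$. This vertex separates $o$ from all later classes, so by (a) the walk is not in a later class at time $T_{k-1}$. By the previous paragraph it is not in an earlier class. Hence it is at the entry of $\cN_i$.

Finally, couple the true and the idealized walks as follows. For each phase and each vertex, take an independent list of steps other than loops, and let both walks use these lists. Almost surely, for all large $i$, the two walks then follow the same path, up to loops, while $\cN_i$ is run. Each run occupies a finite time interval. So the true walk visits $o$ infinitely often if and only if infinitely many $E_i$ occur. This proves (i) and (ii). \hfill$\Box$

\end{document}
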